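\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cp}{\bar\partial}
\newcommand{\di}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathcal R}
\newcommand{\am}{\mathfrak a}
\newcommand{\sr}{\mathsf r}
\newcommand{\II}{\mathrm{II}}

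\begin{document}
\title{The Sharp Threshold for the Incompressible Limit of a Free-Boundary Liquid with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how large the sound waves may be in the incompressible limit of the free-boundary Euler equations with surface tension. Let $\e$ be the Mach number and $\delta\in[\e^{2/3},1]$ the size of the acoustic part of the data. For sufficiently smooth data, with vorticity allowed, we prove Sobolev estimates uniform in $\e$ up to times of order $\delta^{-1}\e^{2/3}\log(1/\e)$, within the lifespan of the incompressible flow. We also show that this time scale is optimal, because sound waves excite short capillary waves by parametric resonance. Uniform estimates on a fixed time interval therefore hold if $\delta=O(\e^{2/3}\log(1/\e))$ and fail if $\delta$ is of larger order. Earlier inviscid results assume a bounded initial pressure gradient, which corresponds to $\delta=O(\e)$. In particular, the uniform estimates for ill-prepared data that are known in fixed domains are false for this problem.
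\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We study an inviscid compressible liquid filling the layer
\[
\DD_t=\{(x',x_3)\in\mathbb T^2\times\mathbb R:\ \psi^-(t,x')<x_3<1+\psi^+(t,x')\},\qquad \mathbb T=\mathbb R/2\pi\mathbb Z,
\]
both of whose faces are free. With $D_t=\p_t+u\cdot\nabla$, the velocity $u$, density $\rho>0$ and pressure $p$ obey
\begin{equation}\label{CE}
\begin{cases}
\rho D_tu+\nabla p=0,\qquad D_t\rho+\rho\di u=0,\qquad p=\dfrac{\rho^\gamma-1}{\gamma\e^2} &\text{in }\DD_t,\\[4pt]
\p_t\psi=u\cdot N,\qquad p=\sigma\HH &\text{on }\p\DD_t .
\end{cases}
\end{equation}
Here $\gamma\ge1$ and $\sigma>0$ are fixed, $\psi=\psi^\pm$, $N=(-\p_1\psi,-\p_2\psi,1)$, and $\HH$ is the mean curvature. The parameter $\e$ is the Mach number. As $\e\to0$ one expects convergence to a solution $(u^\circ,p^\circ,\psi^\circ)$ of
\begin{equation}\label{IE}
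\p_tu^\circ+u^\circ\cdot\nabla u^\circ+\nabla p^\circ=0,\qquad \di u^\circ=0\qquad\text{in }\DD^\circ_t,
\end{equation}
with the same boundary conditions. Disconzi and Luo \cite{DL} proved this for well-prepared data; their sound speed parameter is $\kappa=\e^{-2}$. The aim of this paper is to find how much preparation is really needed.

\subsection{Graph coordinates and the reference domain}\label{s:coord}
Let $\Omega=\mathbb T^2\times(0,1)$ and $\Gamma=\p\Omega$. We view $\psi$ as one function on $\Gamma$, and set $\nu=1$ on the upper face and $\nu=-1$ on the lower one. With $\cp=(\p_1,\p_2)$, the outer unit normal and the curvature are
\[
n=\nu N/|N|,\qquad \HH=-\nu\,\cp\cdot(\cp\psi/|N|).
\]
As in \cite{Lannes}, we flatten $\DD_t$ by a smoothing map $\Phi(t,y)=(y',\varphi(t,y))$, where
\[
\varphi=y_3+\mathcal P\psi,\qquad \mathcal P\psi=y_3e^{-\iota(1-y_3)\langle\cp\rangle}\psi^++(1-y_3)e^{-\iota y_3\langle\cp\rangle}\psi^- .
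\]
Functions on $\DD_t$ are identified with their pull-backs to $\Omega$, and $u^\circ$ is pulled back by its own map $\Phi^\circ$. We write $\|\cdot\|_\ell$ and $|\cdot|_\ell$ for the norms of $H^\ell(\Omega)$ and $H^\ell(\Gamma)$. Then $\|\mathcal Pf\|_{\ell+1/2}\lesssim|f|_\ell$ and $\p_3\varphi=1+\psi^+-\psi^-+O(\iota|\psi|_3)$. The constant $\iota>0$ is fixed so small that $\p_3\varphi^\circ$ is at least half the minimal thickness of $\DD_t^\circ$.

\subsection{Background}
In a fixed domain the incompressible limit was first justified for well-prepared data \cite{Ebin,KM,Schochet}. Uniform estimates were later obtained for ill-prepared data, which carry sound waves of size one \cite{Ukai,MS,Alazard}.

For a free boundary, the limit is due to Lindblad and Luo \cite{LL,Luo} when $\sigma=0$ and to Disconzi and Luo \cite{DL} when $\sigma>0$. Luo and Zhang \cite{LZ} obtained estimates uniform in both $\e$ and $\sigma$, and reduced the preparation to two bounded time derivatives of the velocity. Zhang \cite{Zhang} studied current-vortex sheets, and developed a framework that dispenses with bounds on higher time derivatives. Gu and Wang \cite{GW} treated heat-conducting flows. All these results assume that the pressure gradient, and hence $\p_tu$, is initially bounded uniformly in $\e$. To our knowledge, the only multidimensional free-boundary result beyond this assumption is for viscous fluids: Masmoudi, Rousset and Sun \cite{MRS} allow sound waves of size $\e^{1/2}$, and their proof uses the viscosity.

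The obstruction we find is familiar in physics. Benjamin and Ursell \cite{BU} explained Faraday waves on a vibrated liquid by Mathieu's equation, and the same resonance underlies ultrasonic atomization \cite{Lang}. We are not aware of an earlier rigorous use of it in the low Mach number limit.

\subsection{The size of the sound waves}\label{s:size}
A sound wave with velocity of size $\delta$ has $\di u\sim\delta$ and $p\sim\p_tu\sim\delta/\e$. Thus $\delta=\e$ describes well-prepared data and $\delta=1$ ill-prepared data. Throughout the paper,
\begin{equation}\label{lambda}
\e^{2/3}\le\delta\le1,\qquad \mu=\e^{-2/3},\qquad \lambda=\delta\mu\ge1 .
\end{equation}
The following heuristic explains these scales. The sound wave gives the boundary an acceleration $a(t)$ of size $\delta/\e$ and frequency $1/\e$. A capillary wave of wavenumber $k$ then roughly obeys $\ddot X+(\sigma k^3+ka(t))X=0$. This equation is resonant when $k\sim\mu$, and its growth rate there is of order $\lambda$.

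\subsection{The main results}
A \emph{smooth solution} of \eqref{CE} is one that is $C^\infty$ up to the boundary.

\begin{thm}[Uniform estimates and convergence]\label{T1}
For every $r\ge4$ there is an integer $M$ with the following property. Let $(u^\circ,p^\circ,\psi^\circ)$ be a smooth solution of \eqref{IE} on $[0,T]$, with space-time $C^M$ norm at most $\mathfrak m$ and with $1+\psi^{\circ+}-\psi^{\circ-}\ge1/\mathfrak m$. There are $c,C,\e_0>0$, depending only on $r,T,\mathfrak m,\sigma,\gamma$, such that the following holds for $\e\le\e_0$ and $\delta\in[\e^{2/3},1]$. Suppose that
\begin{equation}\label{data}
\psi(0)=\psi^\circ(0),\qquad \|u(0)-u^\circ(0)\|_M+\e\|p(0)\|_M\le\delta,
\end{equation}
and let
\[
T_\e=\min\{T,\ c\,\delta^{-1}\e^{2/3}\log(1/\e)\}.
\]
Then every smooth solution of \eqref{CE} on an interval $[0,T']\subset[0,T_\e]$ satisfies there
\begin{gather}
\|u\|_r+|\psi|_{r+1}\le C,\qquad \|\di u\|_r+\e\|p\|_r\le C\delta,\label{res1}\\
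\|u-u^\circ\|_0+|\psi-\psi^\circ|_1\le C\delta.\label{res2}
\end{gather}
\end{thm}

By interpolation, $(u,\psi)$ converges to $(u^\circ,\psi^\circ)$ in $H^{r'}\times H^{r'+1}$ at the rate $\delta^{1-r'/r}$ for $r'<r$. The next theorem shows that $T_\e$ cannot be improved, even when the incompressible flow is at rest.

\begin{thm}[Instability]\label{T2}
For every $M\ge1$ there are $c,C>0$ and a sequence $\e\to0$ with the following property. For each $\e$ in the sequence and each $\delta\in[\e^{2/3},1]$ there are smooth data, compatible to all orders, with
\[
\psi(0)=0,\qquad p(0)=0,\qquad \|u(0)\|_M\le\delta,
\]
such that any smooth solution on $[0,T^\e]$, where $T^\e=C\delta^{-1}\e^{2/3}\log(1/\e)$, satisfies
\begin{equation}\label{infl}
\sup_{t\le T^\e}\|\nabla u\|_{L^\infty(\DD_t)}\ge c\,\delta\e^{-2/3},\qquad \sup_{t\le T^\e}|\psi|_{5/2}\ge c\,\delta\e^{-2/3}.
\end{equation}
\end{thm}

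The two theorems together give the threshold.

\begin{cor}\label{C1}
Let $\delta=\delta(\e)\in[\e^{2/3},1]$ and $L(\e)=\delta/(\e^{2/3}\log(1/\e))$.
\begin{enumerate}
\item If $L$ is bounded, then \eqref{res1} and \eqref{res2} hold for all data \eqref{data} on a time interval independent of $\e$. If $L\to0$, they hold on all of $[0,T]$.
\item If $L\to\infty$, then, however large $M$ is, there is no $T'>0$ such that all compatible data \eqref{data} with $u^\circ=0$, $\psi^\circ=0$ have smooth solutions on $[0,T']$ with $\nabla u$ bounded uniformly in $\e$.
\end{enumerate}
\end{cor}

So $\p_tu(0)$ may be as large as $\e^{-1/3}\log(1/\e)$, and no larger. For ill-prepared data the uniform estimates last for a time of exact order $\e^{2/3}\log(1/\e)$. Finally, admissible data exist near every incompressible flow.

\begin{thm}\label{T3}
Let $(u^\circ,p^\circ,\psi^\circ)$ be a smooth solution of \eqref{IE}, and fix $M$. For small $\e$ there are smooth data, compatible to all orders, with $\psi(0)=\psi^\circ(0)$ and $\|u(0)-u^\circ(0)\|_M+\e\|p(0)\|_M=O(\e)$. They remain compatible if arbitrary functions in $C_c^\infty(\DD_0)$ are added to $u(0)$ and $\e p(0)$, provided the density stays positive.
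\end{thm}

\begin{rmk}
The integer $M$ in Theorem \ref{T1} is large, and we have not tried to reduce it. The theorem removes the preparation of the data, but it does not contain the $H^4$ results of \cite{DL,LZ} for well-prepared data. Our constants also depend on $\sigma$.
\end{rmk}

\subsection{On existence of solutions}
Like the main estimate of \cite{DL}, Theorem \ref{T1} is an a priori estimate. The local theory for fixed $\e$ is developed in \cite{CHS,LZ}, and \cite[Section 1.5]{DL} explains how uniform estimates turn it into existence on a uniform interval. We do not revisit this. The only fact about \eqref{CE} that we take from this theory is the uniqueness of smooth solutions \cite{CHS}, which is used in Section \ref{s:inst} to propagate symmetries.

\subsection{Strategy, organization of the paper, and discussion of the difficulties}
The main difficulty is that the Taylor coefficient $-\p_np$ is unbounded. It has size $\delta/\e$, so a direct energy estimate grows at the rate $\delta/\e$. We must lower this rate to exactly $\lambda$, since any further loss would destroy the logarithm. We combine two estimates.

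The first, in Sections \ref{s:energy} and \ref{s:weighted}, controls a large number $m$ of the derivatives $\e\p_t$ and $\mu^{-1}\p_y$. This is the scaling of the resonant capillary waves. The estimate shows that the sound waves keep the size $\delta$, and that there is very little energy at wavenumbers much larger than $\mu$.

The second, in Section \ref{s:curv}, controls $s\ll m$ unweighted derivatives through the equation for $\HH$. There the sound waves act as a force of size $\delta/\e$, which is the time derivative of a quantity of size $\delta$. We split this force at wavenumber $\mu$. The high part gains $\mu^{-1/2}$, and the low part is integrated in time at the cost of a factor $\mu$. Both contribute $\lambda$, because $\mu^{-1/2}\delta/\e=\mu\delta$. On $[0,T_\e]$ the two estimates lose only a small power of $\e$, and interpolation recovers it.

Theorem \ref{T2} is proved in Section \ref{s:inst} using only the physical energy. Testing the equations against a suitable eigenfunction gives Mathieu's equation, with errors bounded by the relative energy. An invariant cone then shows that the resonant mode dominates. Section \ref{s:data} constructs the data.

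Several tools are borrowed. Estimates with $\e\p_t$ are standard in fixed domains \cite{MS,Alazard}. The use of weighted time derivatives with div-curl estimates for this problem follows \cite{DL}, and the good unknown is Alinhac's \cite{Alinhac}. The curvature equation and its energy come from Shatah and Zeng \cite{SZ}. Luo and Zhang \cite{LZ} already split the pressure into a harmonic and a wave part, and coupled an unweighted norm to a higher weighted one. The relative energy goes back to \cite{Dafermos}, and following a dominant growing mode to its escape time goes back to \cite{GS}.

\subsection{List of notations}
\begin{itemize}
\item $\nabla,\di,\curl,\Delta$ are Eulerian. In Sections \ref{s:prelim}--\ref{s:close}, $\p=\p_y$, and $\p_t$ is taken at fixed $y$.
\item $q=\e p$, $\ d=\di u$, $\ \omega=\curl u$, $\ \bar u=(u_1,u_2)$, $\ Z=\e\p_t$.
\item $\|f\|_{j,\ell}=\sum_{i\le j}\|Z^if\|_\ell$, and $|f|_{j,\ell}$ is defined likewise.
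\item $W=(u,q,\psi)$, $\ W^\circ=(u^\circ,0,\psi^\circ)$, $\ [W]_{j,\ell}=\|u\|_{j,\ell}+\|q\|_{j,\ell}+|\psi|_{j,\ell+1}$.
\item $\Delta_D^{-1}$ is the inverse of $\Delta$ on $\DD_t$ with zero boundary values.
\item Constants in $\lesssim$ and $O(\cdot)$ never depend on $\e$ or $\delta$, and $\e$ is always small.
\end{itemize}

\section{Preliminary results}\label{s:prelim}
\subsection{The equations in the reference domain}
With $\rho=(1+\gamma\e q)^{1/\gamma}$ and $b=\rho^{-\gamma}$, system \eqref{CE} reads
\begin{equation}\label{E}
\begin{cases}
\rho D_tu+\e^{-1}\nabla q=0,\qquad bD_tq+\e^{-1}\di u=0&\text{in }\Omega,\\
\p_t\psi=u\cdot N,\qquad q=\e\sigma\HH=-\e\sigma\nu\,\mathsf M:\cp^2\psi&\text{on }\Gamma,
\end{cases}
\end{equation}
where $\mathsf M=\mathsf M(\cp\psi)$ is the Hessian of $\xi\mapsto\sqrt{1+|\xi|^2}$. Put $J=\p_3\varphi$ and $AX=(JX_1,JX_2,X_3-\bar X\cdot\cp\varphi)$. The matrix $A$ is affine in $\p\varphi$, and
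\[
J\nabla=A^T\p,\qquad J\di X=\p\cdot(AX),\qquad D_t=\p_t+V\cdot\p,\qquad V=J^{-1}(Au-\p_t\varphi\,e_3).
\]
On $\Gamma$ we have $(AX)_3=X\cdot N$ and $V_3=0$. We often use \eqref{E} in the form
\begin{equation}\label{trade}
\nabla q=-\rho(Zu+\e V\cdot\p u),\qquad d=-b(Zq+\e V\cdot\p q),\qquad \p_t\varphi=\mathcal P(u\cdot N).
\end{equation}
Let $h=\int_0^pdp'/\rho$ be the enthalpy, so that $D_tu=-\nabla h$. Taking the divergence and curl gives
\begin{gather}
\di(\rho^{-1}\nabla q)=\e D_t(b\,\e D_tq)-\e\tr(\nabla u)^2,\label{wave}\\
\Delta h=-D_td-\tr(\nabla u)^2,\qquad D_t\omega=\omega\cdot\nabla u-d\,\omega.\label{hom}
\end{gather}
For any function $f$ we also have
\begin{equation}\label{commlap}
\Delta D_tf=D_t\Delta f+2\nabla u:\nabla^2f+\Delta u\cdot\nabla f .
\end{equation}

\subsection{The interpolation inequality}
\begin{lem}\label{L:int}
Let $f$ be smooth on $[0,t_*]\times\bar\Omega$ and let $K_0\le K_1$. Suppose that $\|f\|_{m,0}\le K_0$ and $\|f\|_s\le K_1$ on $[0,t_*]$, and that $\|f(0)\|_{m,s}\le K_1$. If $\ell\ge0$ and $\ell/s+j/m<1$, then
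\[
\|f\|_{j,\ell}\lesssim K_0^{1-\ell/s}K_1^{\ell/s}\quad\text{on }[0,t_*],
\]
with a constant independent of $t_*$. The same holds on $\Gamma$.
\end{lem}
\begin{proof}
We may assume $\ell>0$. Extend $f$ to $t<0$ by its Taylor polynomial of degree $m$ at $t=0$, times a cutoff in $t/\e$. Extend it in space to $\mathbb T^2\times\mathbb R$. The bounds persist up to constants. Let $f_n$ be the Littlewood--Paley piece at frequency $2^n$. The Landau--Kolmogorov inequality on a half-line gives
\[
\|Z^if_n\|_0\lesssim\min(K_0,2^{-ns}K_1)^{1-i/m}K_0^{i/m},\qquad i\le j .
\]
Multiply by $2^{n\ell}$ and sum. As $0<\ell<s(1-i/m)$, the sum is dominated by the term with $2^{ns}\approx K_1/K_0$.
\end{proof}

\subsection{The linear energy inequality}
\begin{lem}\label{L:lin}
Let $(u,q,\psi)$ solve \eqref{E}, with $\rho^{\pm1}$ and $J^{\pm1}$ bounded. Suppose that
\begin{equation}\label{lin}
\begin{cases}
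\rho D_tU+\e^{-1}\nabla Q=F,\qquad bD_tQ+\e^{-1}\di U=G&\text{in }\Omega,\\
\e^{-1}Q=-\nu\sigma\,\cp\cdot(\mathsf M_1\cp\zeta+B)+a\zeta,\qquad U\cdot N=\p_t\zeta+\mathsf b\cdot\cp\zeta+\mathsf c\,\zeta&\text{on }\Gamma,
\end{cases}
\end{equation}
with $\mathsf M_1$ symmetric. Let $L\ge1$ bound $\|\nabla u\|_{L^\infty}$ and the $W^{1,\infty}$ norms of $\mathsf M_1,\p_t\mathsf M_1,\mathsf b,\mathsf c$. Set $\mathsf e=\|U\|_0+\|Q\|_0+|\zeta|_1$ and
\[
E=\frac12\int_{\DD_t}(\rho|U|^2+bQ^2)\,dx+\sigma\int_\Gamma\Big(\frac12\mathsf M_1\cp\zeta+B\Big)\cdot\cp\zeta\,dy'.
\]
Then
\[
\frac{dE}{dt}+\int_\Gamma\nu a\zeta\,U\cdot N\,dy'\lesssim L^2\mathsf e\,\big(\mathsf e+\|F\|_0+\|G\|_0+|B|_1+|\p_tB|_0\big).
\]
\end{lem}
\begin{proof}
Multiply the interior equations by $U$ and $Q$, and use $D_t\rho=-\rho d$ and $D_tb=\gamma bd$. The singular terms combine into $-\e^{-1}\int_\Gamma\nu Q\,U\cdot N$, which equals
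\[
\sigma\int_\Gamma\cp\cdot(\mathsf M_1\cp\zeta+B)\,(\p_t\zeta+\mathsf b\cdot\cp\zeta+\mathsf c\,\zeta)-\int_\Gamma\nu a\zeta\,U\cdot N .
\]
The part containing $\p_t\zeta$ is minus the derivative of the boundary term in $E$, plus $\sigma\int(\frac12\p_t\mathsf M_1\cp\zeta+\p_tB)\cdot\cp\zeta$. The other terms containing $B$ are $O(L|B|_1|\zeta|_1)$. Those containing $\mathsf M_1$ are $O(L^2|\zeta|_1^2)$ after integration by parts, because $\mathsf M_1$ is symmetric.
\end{proof}

\section{Energy estimates}\label{s:energy}
This section and the next prove Theorem \ref{T1}. Fix a multiple $s$ of $3$ with $s\ge\max(r+1,99)$, and put
\[
m=48s^2,\qquad m_0=2m/3,\qquad m_1=m/2+4,\qquad M=4m .
\]
The number $\eta>0$ will be small in terms of $s$ only. No constant below depends on the number $c\le1$ in $T_\e$.

At $t=0$, \eqref{data} gives $\|d\|_{M-1}+\|q\|_M\lesssim\delta$. Equations \eqref{trade} express each further derivative $Z$ through at most two space derivatives. By induction,
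\begin{equation}\label{t0}
\|Z^j(u,q)(0)\|_m\lesssim\delta,\qquad |Z^j\psi(0)|_{m+1}\lesssim\e,\qquad 1\le j\le m .
\end{equation}

\subsection{The a priori assumptions}
We assume that, on an interval $[0,t_*]\subset[0,T']$, we have $J\ge1/(4\mathfrak m)$ and
\begin{equation}\label{boot}
[W-W^\circ]_{m,0}\le\delta\e^{-\eta},\qquad [W]_{0,s}\le\e^{-\eta},\qquad [W]_{m-l,l}\le\mu^l\e^{-\eta}\quad(1\le l\le m).
\end{equation}
To treat all $\delta$ together, set
\[
\Theta=1\ \text{ if }\delta\le\e^{1/2},\qquad \Theta=\e^{-\eta}\ \text{ if }\delta>\e^{1/2}.
\]
In the second case $T_\e\le\e^{1/6}\log(1/\e)$. The powers $\Theta^C$ that occur below have $C$ bounded in terms of $s$. For small $\eta$ they therefore satisfy
\begin{equation}\label{Theta}
\Theta^C\le\e^{-1/100},\qquad \e\Theta^C\le\delta,\qquad \Theta^CT_\e\lesssim1,
\end{equation}
and $\Theta^CT_\e\lesssim\e^{1/7}$ if $\delta>\e^{1/2}$. We call $(j,\ell)$ \emph{admissible} if
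\[
j\le4s\ \text{ and }\ \ell\le s-\tfrac14,\qquad\text{or}\qquad j\le\tfrac34m\ \text{ and }\ \ell\le\tfrac15s .
\]

\begin{lem}\label{L:crude}
For admissible $(j,\ell)$ we have $[W]_{j,\ell}\lesssim\Theta$ and $|\psi-\psi^\circ|_{j,\ell+1}\lesssim\e^\eta$. Moreover, let $f\in\{u,q\}$, $j\le4s$, $\ell\le s$, $0\le\tau\le2$ and $K\ge\e$. Then
\begin{equation}\label{super}
\|f\|_{j,\ell}\le K\quad\Longrightarrow\quad\|f\|_{j,\ell+\tau}\lesssim K\e^{-3\tau/4},
\end{equation}
and the same holds for $|\psi|_{j,\ell+1}$.
\end{lem}
\begin{proof}
Apply Lemma \ref{L:int} to $(u-u^\circ,q,\langle\cp\rangle(\psi-\psi^\circ))$, using \eqref{t0} and \eqref{boot}. For admissible $(j,\ell)$ and $\ell'=\ell+\frac18$ we have $\ell'/s+j/m<1$, so
\[
[W-W^\circ]_{j,\ell'}\lesssim\delta^{1/(8s)}\e^{-\eta}.
\]
If $\delta\le\e^{1/2}$, this is $O(\e^\eta)$. If $\delta>\e^{1/2}$, it is $O(\Theta)$. In that case the kinematic condition gives $|\p_t\psi|_{j,0}\lesssim\Theta^2$, hence $|\psi-\psi^\circ|_{j,0}\lesssim\Theta^2(T_\e+\e)\lesssim\e^{1/7}$. Interpolating between $H^0$ and $H^{\ell'+1}$ gives the bound for $\psi$.

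For \eqref{super}, interpolate between $H^\ell$ and $H^{m-j}$ using the last bound in \eqref{boot}. The loss is at most $\mu^{\tau(m-j+2)/(m-j-\ell)}\le\mu^{9\tau/8}=\e^{-3\tau/4}$.
\end{proof}

Thus $\varphi$, $\rho$ and $b$ are bounded in all admissible norms, and $\rho$ is close to $1$. The estimates in the Appendix hold with uniform constants. Also $\|V\|_{j,\ell}\lesssim\Theta^C$ for admissible $(j,\ell)$.

\subsection{Bounds for $q$}
For $k\le m$ define
\[
\X_k=\delta+\sum_{j=1}^k\big(\|Z^j(u,q)\|_0+|Z^j\psi|_1\big),\qquad \Y_k=1+\|u\|_{k-1,1}+|\psi|_{k-1,2},\qquad \am=\X_{m_0}.
\]
The quantity $\am$ measures the sound waves. By Lemma \ref{L:crude}, $\am+\Y_{m_0}\lesssim\Theta$.

\begin{lem}\label{L:q}
We have $\|q\|_{m_1,18}+\|Zu\|_{m_1,17}+\|q\|_{2,s-1/2}\lesssim\am$.
\end{lem}
\begin{proof}
By \eqref{trade}, $\|\p q\|_{m_0-1,0}\lesssim\am+\e\Theta^C$. On $\Gamma$ we have $|q|_{m_0-1,0}\lesssim\e$. So Poincar\'e's inequality and \eqref{Theta} give $\|q\|_{m_0-1,1}\lesssim\am$.

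Let $\ell\ge2$, with $(j+2,\ell)$ admissible. The right side of \eqref{wave} is $Z(bZq)$ plus terms whose $\|\cdot\|_{j,\ell-2}$ norm is $O(\e\Theta^C)$. Apply $Z^i$ for $i=0,\dots,j$ in turn, and use \eqref{A:dir}. The commutators with the elliptic operator contain fewer than $i$ time derivatives of $q$, so they were estimated at earlier steps. We obtain
\[
\|q\|_{j,\ell}\lesssim\|q\|_{j+2,\ell-2}+\e\Theta^C+\e|\psi|_{j,\ell+3/2}.
\]
Iterate from $(j,\ell)=(m_1,18)$ and from $(2,s-\frac12)$ until $\ell\le1$, rounding $\ell$ up to $2$ if it lies in $(1,2)$. All pairs are admissible, and $j$ stays below $m_0$. The last term is $O(\e)$, except at $(2,s-\frac12)$, where \eqref{super} bounds it by $\e^{13/16}\le\delta$. This proves the bounds for $q$. The bound for $Zu$ follows from \eqref{trade}.
\end{proof}

\subsection{The energy estimate for time derivatives}
Let $\Theta_1=1+\sup_{[0,t_*]}(\|u\|_{17}+\am)$, so that $\Theta_1\lesssim\Theta$.

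\begin{prop}\label{P:time}
For $k\in\{m_0,m\}$,
\begin{equation}\label{time}
\X_k(t)^2\lesssim\delta^2+\Theta_1^C\Big(\e^2\Y_k(t)^2+\int_0^t(\X_k+\e\Y_k)(\X_k+\am\Y_k)\Big).
\end{equation}
\end{prop}
\begin{proof}
We drop the index $k$. Until the last step, constants may contain a fixed power of $\Theta_1$. Note that $\e\le\am\le\X$.

\emph{Step 1: the factors.} The functions below obey the stated bounds for $j\ge1$.
\[
\begin{array}{c|c|c}
f&\|Z^jf\|_{L^\infty},\ j\le m/2+2&\|Z^jf\|_0\\ \hline
u,\ q&\am&\X\quad(j\le k)\\
\varphi,\ \p\varphi&\e&\e\Y\quad(j\le k)\\
\p u,\ \p_t\varphi,\ \p^2\varphi&\am&\Y\quad(j<k)\\
\p q&\am&\X+\e\Y\quad(j<k)
\end{array}
\]
The $L^\infty$ bounds follow from Lemma \ref{L:q} and the identity $Z^j\varphi=\e\mathcal PZ^{j-1}(u\cdot N)$. They remain true with one more space derivative, and the bound for $\p q$ also holds for $j=0$. The $L^2$ bounds in the second and third rows follow from the same identity and
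\[
|Z^{j-1}(u\cdot N)|_{1/2}\lesssim\|Z^{j-1}(Au)\|_1\lesssim\Y,\qquad j\le k.
\]
The last row then follows from \eqref{trade}. In every product below, the factor with the most time derivatives is put in $L^2$ and the others in $L^\infty$.

\emph{Step 2: the good unknowns.} Fix $1\le i\le k$. Put $\theta=Z^i\varphi$, $\zeta=Z^i\psi$, and
\[
U_0=Z^iu-\theta\nabla_3u,\qquad Q=Z^iq-\theta\nabla_3q,\qquad AU_1=\sum_{0<j<i}\binom ijZ^jA\,Z^{i-j}u,\qquad U=U_0+U_1 .
\]
Write the interior equations as $\mathcal F(u,q,\varphi)=0$, with the second one in the form $JbD_tq+\e^{-1}\p\cdot(Au)=0$. Then $Z^i\mathcal F$ is the linearization $\mathcal F'(Z^iu,Z^iq,\theta)$ plus products containing at least two differentiated factors. Since the equations do not depend on the choice of flattening, $\mathcal F'(\theta\nabla_3u,\theta\nabla_3q,\theta)=0$ on solutions. So the linear part equals $\mathcal F'(U_0,Q,0)$. The products coming from $\p\cdot(Au)$ add up to exactly $J\di U_1$. Hence the interior equations in \eqref{lin} hold with
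\begin{align*}
F&=-\rho\,U_0\cdot\nabla u-(\p_q\rho)\,Q\,D_tu+\rho D_tU_1-\mathcal C_1,\\
G&=-b\,U_0\cdot\nabla q-(\p_qb)\,Q\,D_tq-J^{-1}\mathcal C_2,
\end{align*}
where $\mathcal C_1$ and $\mathcal C_2$ collect the remaining products. We claim that
\begin{equation}\label{FG}
\|F\|_0+\|G\|_0\lesssim\X+\am\Y .
\end{equation}
The terms linear in $(U_0,Q)$ have bounded coefficients, because $\p_q\rho$ and $\p_qb$ are $O(\e)$. The other terms are of four kinds.
\begin{itemize}
\item Those from $\rho\p_tu$, $Jb\p_tq$ and $\p_tU_1$ carry a factor $\e^{-1}$. Each contains a differentiated factor $\e q$ or $\p\varphi$, and a factor $Z^j(u,q)$ with $1\le j\le k$. They are bounded by $\e^{-1}(\e\X+\e\Y\am)$.
\item Those from $\e^{-1}J^{-1}A^T\p q$ contain a differentiated factor $\p\varphi$, and a factor $Z^j\p q$ with $0\le j<k$. They are bounded by $\e^{-1}(\e(\X+\e\Y)+\e\Y\am)$.
\item Those from $\rho V\cdot\p u$ and $JbV\cdot\p q$ contain at least two entries of the table with $j<k$. They are bounded by $\am(\X+\Y)$.
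\item The term $V\cdot\p U_1$ is of the same kind as the last, with $\p^2\varphi$ allowed as a factor.
\end{itemize}
This proves \eqref{FG}. The table also gives
\begin{equation}\label{equiv}
\|U-Z^iu\|_0+\|Q-Z^iq\|_0+|\zeta|_0\lesssim\e(\X+\Y).
\end{equation}

Now apply $Z^i$ to $\p_t\psi=(Au)_3$ and to $q=\e\sigma\HH$. By the choice of $U_1$, the boundary conditions in \eqref{lin} hold exactly, with
\[
\mathsf M_1=\mathsf M,\qquad \mathsf b=\bar u,\qquad \mathsf c=-\nabla_3u\cdot N,\qquad a=-\e^{-1}\nabla_3q .
\]
Here $B=Z^i(\cp\psi/|N|)-\mathsf M\cp\zeta$ is a sum of products of at least two factors $Z^j\cp\psi$ with $1\le j<i$. Therefore
\[
|B|_0\lesssim\e\X,\qquad |\p_tB|_0\lesssim\X,\qquad |B|_1\lesssim\e\Y .
\]
Lemma \ref{L:lin} yields
\[
\frac{dE}{dt}+\int_\Gamma\nu a\zeta\,U\cdot N\lesssim(\X+\e\Y)(\X+\am\Y).
\]

\emph{Step 3: the Taylor term.} We have $|a|+|\cp a|+|Za|\lesssim\am/\e$ pointwise. If $i=1$, then $|\zeta|\lesssim\e$ and $|U|\lesssim\am$ pointwise, so the boundary integral is $O(\am^2)$.

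If $i\ge2$, every term of $\zeta=\e Z^{i-1}(u\cdot N)$ contains a differentiated factor. The trace inequality $|f|_0^2\lesssim\|f\|_0\|f\|_1$ then gives $|\zeta|_0^2\lesssim\e^2\X\Y$. Insert $U\cdot N=\p_t\zeta+\bar u\cdot\cp\zeta+\mathsf c\,\zeta$ and integrate by parts:
\[
\int_\Gamma\nu a\zeta\,U\cdot N=\frac d{dt}\int_\Gamma\frac{\nu a}2\zeta^2+O(\am\X\Y),\qquad \Big|\int_\Gamma\nu a\zeta^2\Big|\lesssim\e\am\X\Y .
\]

\emph{Step 4.} Integrate in time, use \eqref{t0}, and sum over $i$. The coercivity constant of $E$ depends only on $\rho$, $J$ and $\mathsf M$, so it is independent of $\Theta_1$. By \eqref{equiv} and Young's inequality, the terms at time $t$ are bounded by a small multiple of $\X^2$ plus $C\Theta_1^C\e^2\Y^2$. This gives \eqref{time}.
\end{proof}

\subsection{The sound waves keep their size}
\begin{prop}\label{P:ac}
On $[0,t_*]$,
\[
\am+\|d\|_{s-1/2}+\e\|D_td\|_{s-1/2}\lesssim\delta,\qquad \|u\|_{s-1/4}\lesssim1 .
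\]
In particular $\Theta_1\lesssim1$.
\end{prop}
\begin{proof}
Take $k=m_0$ in \eqref{time}. Since $\Y_{m_0}\lesssim\Theta$, we get $\am^2\lesssim\delta^2+\Theta^C\int_0^t\am^2$. By \eqref{Theta} and Gronwall's inequality, $\am\lesssim\delta$.

Lemma \ref{L:q} and \eqref{super} now give $\|q\|_{2,s-1/2+\tau}\lesssim\delta\e^{-3\tau/4}$ for $0\le\tau\le2$, and $\|V\|_{s+1/2}\lesssim\Theta^C\e^{-9/16}$. Insert these in the formula for $d$ in \eqref{trade}, and use \eqref{A:prod}. This gives
\[
\|d\|_{1,s-1/2}\lesssim\delta,\qquad \|d\|_{s+1/2}\lesssim\delta\e^{-3/4}.
\]
As $\e D_td=Zd+\e V\cdot\p d$, the first assertion follows.

If $\delta\le\e^{1/2}$, the bound for $u$ is part of Lemma \ref{L:crude}. Otherwise let $\phi=\Delta_D^{-1}d$ and $v=u-\nabla\phi$. Then $\|\nabla\phi\|_s\lesssim\delta$, and
\[
D_tv=-\nabla(h+D_t\phi)+\nabla u_j\nabla_j\phi .
\]
By \eqref{hom} and \eqref{commlap}, the large term $D_td$ cancels in $\Delta(h+D_t\phi)$. On $\Gamma$ we have $D_t\phi=0$, and $h$ is bounded in $H^{3/2}$. Hence $\|\p_tv\|_0\lesssim\Theta^C$, so $\|v(t)-v(0)\|_0\lesssim\e^{1/7}$. Interpolating with $\|v\|_s\lesssim\e^{-\eta}$ gives $\|v\|_{s-1/4}\lesssim1$.
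\end{proof}

\section{Closing the estimate}\label{s:close}
From now on no constant involves $\Theta$.

\subsection{Bounds for the weighted space derivatives}\label{s:weighted}
Let $\Z=(Z,\mu^{-1}\p_1,\mu^{-1}\p_2,\mu^{-1}\p_3)$. A multi-index is \emph{tangential} if it contains no $\p_3$. Define
\[
\Psi=\delta+\sum_{\substack{1\le|\alpha|\le m\\ \text{tangential}}}|\Z^\alpha\psi|_1,\qquad
\E=\Psi+\sum_{1\le|\alpha|\le m}\|\Z^\alpha(u,q)\|_0,\qquad
\langle f\rangle=\sum_{|\alpha|<m}\|\Z^\alpha f\|_0 .
\]
Since $\mu\delta\ge1$, we have
\begin{equation}\label{EY}
\X_m\lesssim\E,\qquad \Y_m\lesssim\mu\E,\qquad [W]_{m-l,l}\lesssim\mu^l\E\quad(1\le l\le m).
\end{equation}

\begin{prop}\label{P:top}
On $[0,t_*]$ we have $\E(t)\lesssim\delta e^{C\lambda t}$.
\end{prop}
\begin{proof}
\emph{Step 1: products.} Lemmas \ref{L:crude} and \ref{L:q} and Proposition \ref{P:ac} give $[W]_{m_1,17}\lesssim1$. Interpolate with the last bound in \eqref{boot}. For $j+l\le m_1$ and $l>12$, the norm $[W]_{j,l+5}$ is bounded by $\mu$ raised to the power
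\[
\frac{(m-j+1)(l-12)}{m-j-17}\le l .
\]
So $\Z^\alpha(u,q,\p\varphi,V)$ is bounded in $H^5$ for $|\alpha|\le m_1$, and $\Z^\alpha\psi$ is bounded in $H^6(\Gamma)$ for tangential $\alpha$ in this range. If $\alpha\ne0$, then either $\alpha$ contains a space derivative, which gains $\mu^{-1}\le\delta$, or the table in Proposition \ref{P:time} applies. Thus
\begin{equation}\label{low}
\|\Z^\alpha\p\varphi\|_{W^{1,\infty}}\lesssim\mu^{-1},\qquad \|\Z^\alpha V\|_{L^\infty}\lesssim\delta,\qquad 1\le|\alpha|\le m/2+2 .
\end{equation}
For high derivatives, $\|\Z^\alpha\p\varphi\|_0\lesssim\Psi$ when $1\le|\alpha|\le m$. The trace inequality and \eqref{trade} give, for $1\le|\alpha|<m$,
\begin{equation}\label{high}
|\Z^\alpha\p_t\psi|_0\lesssim\mu^{1/2}\E\quad(\alpha\text{ tangential}),\qquad \|\Z^\alpha V\|_0\lesssim\mu^{1/2}\E .
\end{equation}
Leibniz' rule now shows that, for $|\alpha|<m$,
\begin{equation}\label{comm}
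\|\Z^\alpha\nabla u-\nabla\Z^\alpha u\|_0\lesssim\E .
\end{equation}
Applied to \eqref{trade}, it also gives
\begin{equation}\label{qd}
\langle\p q\rangle+\langle d\rangle\lesssim\E+\e\mu\E\lesssim\E .
\end{equation}

\emph{Step 2: the boundary.} Let $\alpha$ be tangential with $1\le|\alpha|<m$. Apply $\Z^\alpha$ to $-\sigma\nu\,\mathsf M:\cp^2\psi=\e^{-1}q$. The commutator with $\mathsf M$ is $O(\mu\E)$ in $H^1(\Gamma)$. By \eqref{qd} and \eqref{A:surf}, $|\Z^\alpha\psi|_{5/2}\lesssim\e^{-1}\E=\mu^{3/2}\E$. Interpolation gives
\[
\mu^{-1}|\Z^\alpha\psi|_2\lesssim\E^{2/3}|\Z^\alpha\psi|_1^{1/3}.
\]
Also $\mu^{-1}|\psi|_2\lesssim\delta$. By induction on the number of space derivatives,
\begin{equation}\label{Psi}
\Psi\lesssim\X_m^\vartheta\E^{1-\vartheta},\qquad \vartheta=3^{-m}.
\end{equation}

\emph{Step 3: the velocity.} For the same $\alpha$ write $\Z^\alpha u\cdot N=\Z^\alpha\p_t\psi-[\Z^\alpha,N]\cdot u$. The commutator is the trace of a function whose $H^1(\Omega)$ norm is $O(\E+\mu\Psi)$. We have $|\Z^\alpha\p_t\psi|_1\le\mu^{3/2}\Psi$, and with \eqref{high} this gives $|\Z^\alpha\p_t\psi|_{1/2}\lesssim\mu(\E\Psi)^{1/2}$. Put $\mathcal V=\mu^{-1}\langle\omega\rangle$. The div-curl estimate \eqref{A:dc}, together with \eqref{comm} and \eqref{qd}, yields
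\[
\mu^{-1}\|\Z^\alpha u\|_1\lesssim\mathcal V+\mu^{-1}\E+(\E\Psi)^{1/2}.
\]
This is also true for $\alpha=0$, because $\mu^{-1}\le\Psi$.

For any vector field $X$, the derivative $\p_3X$ is a combination of $\di X$, $\curl X$ and $\cp X$ with bounded coefficients. Using \eqref{comm} again and inducting on the number of factors $\p_3$, we extend the last estimate to all $|\alpha|<m$. Together with \eqref{qd}, \eqref{Psi} and Young's inequality, this proves
\begin{equation}\label{recover}
\E\lesssim\X_m+\mathcal V .
\end{equation}

\emph{Step 4: the vorticity.} Apply $\Z^\alpha$, $|\alpha|<m$, to the vorticity equation in \eqref{hom}. We have $\langle\omega\rangle+\langle\omega\cdot\nabla u-d\,\omega\rangle\lesssim\mu\E$. By \eqref{low} and \eqref{high},
\[
\|[\Z^\alpha,V]\cdot\p\omega\|_0\lesssim\delta\mu\langle\omega\rangle+\mu^{1/2}\E\lesssim\lambda\mu\E .
\]
Since $V$ is tangent to $\Gamma$ and $\mathcal V(0)\lesssim\mu^{-1}\le\delta$, the transport estimate gives $\mathcal V(t)^2\lesssim\delta^2+\lambda\int_0^t\E^2$.

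Finally, take $k=m$ in \eqref{time}. By \eqref{EY} we have $\e\Y_m\lesssim\e^{1/3}\E$ and $\am\Y_m\lesssim\lambda\E$. So \eqref{recover} gives
\[
\E(t)^2\lesssim\delta^2+\e^{2/3}\E(t)^2+\lambda\int_0^t\E^2,
\]
and Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Bounds for the curvature}\label{s:curv}
Let $\N=1+\|u\|_s+|\psi|_{s+1}$. We already know that
\begin{equation}\label{sub}
\|u\|_{s-1/4}+|\psi|_{s+3/4}\lesssim1 .
\end{equation}
Let $f^e$ be the harmonic extension of a boundary function $f$, and $\II$ the second fundamental form. Define
\[
\G f=\p_nf^e,\qquad \mathcal L=-\Delta_{\p\DD_t},\qquad \mathcal J=\mathcal L-|\II|^2,\qquad \B=\mathcal J\p_n\Delta_D^{-1}.
\]
On $\Gamma$ we have $D_t=\p_t+\bar u\cdot\cp$.

\begin{lem}\label{L:ops}
The following bounds hold.
\begin{enumerate}
\item $|\G f|_{\ell-1}\lesssim|f|_\ell$ for $\frac32\le\ell\le s+\frac12$.
\item $|[D_t,\G]f|_{\ell-1}+|[D_t,\mathcal L]f|_{\ell-2}\lesssim|f|_\ell$ for $2\le\ell\le s-1$.
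\item $|\B f|_{s-5/2}\lesssim\|f\|_{s-1}$ and $|\B f|_{s-2}\lesssim\N\|f\|_{s-1/2}$.
\item $|[D_t,\B]f|_{s-7/2}\lesssim\N\|f\|_{s-2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Parts 1 and 3 follow from \eqref{A:dir} and \eqref{A:tame}. For the others, let $*$ denote a contraction whose coefficients are smooth functions of $\cp\psi$. Differentiating the normal, the metric and $\II$ along the flow gives (compare \cite[Section 3]{SZ})
\begin{gather*}
[D_t,\p_n]f=\nabla u*\nabla f,\qquad D_t|\II|^2=\II*\cp^2u+\II*\II*\cp u,\\
[D_t,\mathcal L]f=\cp u*\cp^2f+\cp^2u*\cp f+\cp^2\psi*\cp u*\cp f .
\end{gather*}
Let $g=f^e$ or $g=\Delta_D^{-1}f$. By \eqref{commlap}, the commutator of $D_t$ with the map $f\mapsto g$ is
\[
\Delta_D^{-1}(2\nabla u:\nabla^2g+\Delta u\cdot\nabla g).
\]
In part 2 this function is needed in $H^{\ell+1/2}$, which uses only $\|u\|_{s-1/2}\lesssim1$. In part 4 it is needed in $H^s$, which uses $\|u\|_s\le\N$ once. The other terms are estimated in the same way by \eqref{A:prod}.
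\end{proof}

\begin{lem}\label{L:H}
We have $D_t^2\HH+\sigma\mathcal L\G\HH=\B D_td+R$ with $|R|_{s-5/2}\lesssim\N$.
\end{lem}
\begin{proof}
When a surface moves with velocity $X$, the first variation of its mean curvature is $\mathcal J(X\cdot n)+X^\top\cdot\nabla\HH$. Parametrize the surface by the flow, starting from the graph parametrization at the given time. The curvature is a function of the first two derivatives of the parametrization, and it is linear in the second ones. Therefore
\begin{align}
D_t\HH&=\mathcal J(u\cdot n)+u^\top\cdot\nabla\HH,\label{DH}\\
D_t^2\HH&=-\mathcal J\p_nh-\nabla^\top h\cdot\nabla^\top\HH+\cp u*\cp^2u+\cp^2\psi*\cp u*\cp u,\notag
\end{align}
where we used $D_tu=-\nabla h$. By \eqref{hom},
\[
-\mathcal J\p_nh=-\sigma\mathcal L\G\HH+\B D_td+\sigma|\II|^2\G\HH-\mathcal J\G(h-\sigma\HH)+\B\tr(\nabla u)^2 .
\]
On $\Gamma$, the function $h-\sigma\HH$ is $\e^2\HH^2$ times a smooth function of $\e^2\HH$. So \eqref{super} gives
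\[
|h-\sigma\HH|_{s+1/2}\lesssim\e^2(1+|\psi|_{s+5/2})\lesssim\e^{2-21/16}\le1 .
\]
By \eqref{sub} and Lemma \ref{L:ops}, every remaining term is $O(\N)$ in $H^{s-5/2}(\Gamma)$.
\end{proof}

\begin{prop}\label{P:low}
On $[0,t_*]$ we have $\N(t)\lesssim e^{C\lambda t}$.
\end{prop}
\begin{proof}
\emph{Step 1: splitting the acoustic force.} Let $S$ be the Fourier projection on $\Gamma$ to frequencies at most $\mu$. Put
\[
K=S\B d,\qquad Y=D_t\HH-K .
\]
Since $S$ commutes with $\p_t$, Lemma \ref{L:H} becomes
\begin{equation}\label{sys}
D_t\HH=Y+K,\qquad D_tY+\sigma\mathcal L\G\HH=R',
\end{equation}
where
\[
R'=R+(1-S)\B D_td-S[D_t,\B]d+S(\bar u\cdot\cp\B d)-\bar u\cdot\cp K .
\]
Lemma \ref{L:ops} and Proposition \ref{P:ac} give
\begin{align*}
|K|_{s-1}&\lesssim\mu|\B d|_{s-2}\lesssim\mu\delta\N,\\
|(1-S)\B D_td|_{s-5/2}&\lesssim\mu^{-1/2}|\B D_td|_{s-2}\lesssim\mu^{-1/2}\delta\e^{-1}\N,\\
|S[D_t,\B]d|_{s-5/2}&\lesssim\mu|[D_t,\B]d|_{s-7/2}\lesssim\mu\delta\N,\\
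|S(\bar u\cdot\cp\B d)|_{s-5/2}&\lesssim\mu^{1/2}|\B d|_{s-2}\lesssim\mu^{1/2}\delta\N .
\end{align*}
Consequently
\begin{equation}\label{KR}
|K|_{s-1}+|R'|_{s-5/2}\lesssim\lambda\N,\qquad |K|_{s-5/2}\lesssim\delta .
\end{equation}

\emph{Step 2: the energy.} Write $s=3i+3$, and set $\HH_i=\G(\mathcal L\G)^i\HH$ and $Y_i=(\mathcal L\G)^iY$. Define
\[
E_s=\int_{\p\DD_t}\big(Y_i\,\G Y_i+\sigma\HH_i\,\mathcal L\HH_i\big)\,dS .
\]
By \eqref{DH} and \eqref{KR}, $|Y|_{s-5/2}+|\HH|_{s-1}\lesssim\N$. Hence $|Y_i|_{1/2}+|\HH_i|_1\lesssim\N$. By \eqref{sys}, \eqref{KR} and Lemma \ref{L:ops},
\[
|D_t\HH_i-\G Y_i|_1+|D_tY_i+\sigma\mathcal L\HH_i|_{1/2}\lesssim\lambda\N .
\]
Differentiating the Dirichlet integrals of $f^e$ over $\DD_t$ and of $f$ over $\p\DD_t$ gives
\[
\frac d{dt}\int f\,\G f=2\int D_tf\,\G f+O(|f|_{1/2}^2),\qquad \frac d{dt}\int f\,\mathcal Lf=2\int D_tf\,\mathcal Lf+O(|f|_1^2).
\]
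The two leading terms $\mp2\sigma\int\mathcal L\HH_i\,\G Y_i$ cancel, so $dE_s/dt\lesssim\lambda\N^2$. Since $\|V\|_{s-1}\lesssim1$, the vorticity equation gives $\frac d{dt}\|\omega\|_{s-1}^2\lesssim\N^2$.

\emph{Step 3: coercivity.} By \eqref{sub}, $|Y|_{s-3}+|\HH|_{s-3/2}\lesssim1$. Repeated use of the elliptic estimates \eqref{A:surf} for $\mathcal L$ and $\G$ therefore gives
\[
|Y|_{s-5/2}+|\HH|_{s-1}\lesssim1+E_s^{1/2}.
\]
By \eqref{A:surf}, \eqref{DH} and \eqref{KR}, the same bound holds for $|\psi|_{s+1}+|u\cdot n|_{s-1/2}$. Since $\|d\|_{s-1}\lesssim1$, the div-curl estimate yields $\N^2\lesssim1+E_s+\|\omega\|_{s-1}^2$. Thus $\N(t)^2\lesssim1+\lambda\int_0^t\N^2$.
\end{proof}

\subsection{Comparison with the incompressible flow}
\begin{prop}\label{P:diff}
On $[0,t_*]$ we have $\|u-u^\circ\|_0+|\psi-\psi^\circ|_1\lesssim\delta$.
\end{prop}
\begin{proof}
Extend $u_1^\circ,u_2^\circ,p^\circ$ across $\p\DD_t^\circ$, and extend $u_3^\circ$ by integrating the divergence-free condition vertically. This gives Eulerian fields $\tilde u,\tilde p$, bounded in $C^4$, with $\di\tilde u=0$. Let
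\[
U=u-\tilde u,\qquad Q=q-\e\tilde p,\qquad \zeta=\psi-\psi^\circ .
\]
The residual $\tilde F=\p_t\tilde u+\tilde u\cdot\nabla\tilde u+\nabla\tilde p$, with Eulerian $\p_t$, is Lipschitz and vanishes in $\DD^\circ_t$. Hence $\|\tilde F\|_0\lesssim|\zeta|_0$. Subtracting the equations, we obtain \eqref{lin} with
\begin{gather*}
F=-\rho\,U\cdot\nabla\tilde u-\rho\tilde F+(\rho-1)\nabla\tilde p,\qquad G=-\e bD_t\tilde p,\\
B=0,\qquad \mathsf M_1=\int_0^1\mathsf M(\cp\psi^\circ+\tau\cp\zeta)\,d\tau,\qquad \mathsf b=(\tilde u_1,\tilde u_2).
\end{gather*}
The coefficients $a$ and $\mathsf c$ are difference quotients of $\tilde p$ and $\tilde u$ between the two surfaces, so they are bounded in $W^{1,\infty}$. The normal trace theorem gives $|U\cdot N|_{-1/2}\lesssim\|U\|_0+\|d\|_0\lesssim\|U\|_0+\delta$. This controls both $\int\nu a\zeta\,U\cdot N$ and $\frac d{dt}|\zeta|_0^2$. By Lemma \ref{L:lin},
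\[
\frac d{dt}(E+|\zeta|_0^2)\lesssim E+|\zeta|_0^2+\delta^2,
\]
and $E(0)\lesssim\delta^2$, $\zeta(0)=0$. Apply Gronwall's inequality. Finally, $\|\tilde u\circ\Phi-u^\circ\circ\Phi^\circ\|_0\lesssim|\zeta|_0$.
\end{proof}

\subsection{The continuity argument, proof of Theorem \ref{T1}}
By \eqref{data} and \eqref{t0}, the a priori assumptions hold strictly at $t=0$. As long as they hold, Propositions \ref{P:top}, \ref{P:low} and \ref{P:diff}, the bound $\|q\|_0\lesssim\delta$ and \eqref{EY} give
\[
\delta^{-1}[W-W^\circ]_{m,0}+\N+\max_l\mu^{-l}[W]_{m-l,l}\lesssim e^{C\lambda t}\le\e^{-Cc}.
\]
Also $\|q\|_s\lesssim\delta\e^{-3/8}$ by \eqref{super}, which is not enough when $\delta$ is large. We use instead \eqref{trade}, which gives $\|q\|_s\lesssim\delta+\|Zu\|_{s-1}+\e\N$. Differentiating the same identity once in time is unnecessary: the iteration in Lemma \ref{L:q} applies verbatim at $(j,\ell)=(0,s)$, with $\e|\psi|_{s+3/2}\lesssim\e^{7/16}$ as its boundary term, provided the terms of order $\e$ in \eqref{wave} are bounded in $H^{s-2}$ by \eqref{boot} and \eqref{super}. It yields
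\[
\|q\|_s\lesssim\|q\|_{2,s-2}+\e^{7/16}\lesssim1 .
\]
Choose $c$ with $Cc\le\eta/2$. For small $\e$, all three bounds in \eqref{boot} then hold with a factor $\frac12$ to spare. By Lemma \ref{L:crude}, the lower bound for $J$ also holds strictly. So the assumptions hold on all of $[0,T']$. Since $r\le s-1$, \eqref{res1} follows from \eqref{sub}, Lemma \ref{L:q} and Proposition \ref{P:ac}, and \eqref{res2} is Proposition \ref{P:diff}. \qed

\section{Instability above the threshold}\label{s:inst}
We prove Theorem \ref{T2}. All derivatives in this section are Eulerian, and $z=x_3-\frac12$. For a large integer $k$ define
\begin{equation}\label{reson}
\ell=\sqrt{k^2-\pi^2/4},\qquad \varpi=\sqrt{\sigma k^2\ell},\qquad \e=\frac{\pi}{2\varpi}.
\end{equation}
Then $k\sim\mu$. The symbol $o(1)$ refers to $k\to\infty$, uniformly in $\delta$. We construct data with $\|u(0)\|_M\lesssim\delta$. The argument uses only $\e^{2/3}\lesssim\delta\le1$, so the theorem follows on replacing $\delta$ by a fixed small multiple.

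\subsection{The plane sound wave}
Fix an even function $g\in C_c^\infty(-\frac12,\frac12)$ with
\begin{equation}\label{g}
|g'|\le2,\qquad g_1:=2\int g(z)\cos\pi z\,dz\ge\frac5{2\pi}.
\end{equation}
Such a function is obtained by slightly lowering and smoothing $(1-2|z|)_+$, for which $g_1=8/\pi^2>5/(2\pi)$. Extend $g$ by $g(z+1)=-g(z)$, and set $G(z)=\int_0^zg$ and $\mathsf g(\tau)=g(\frac12+\tau)$. The function $\mathsf g$ is odd and $2$-periodic, and the mean of $\mathsf g(\tau)\sin\pi\tau$ is $-g_1/2$.

\begin{lem}\label{L:plane}
On $[0,T^\e]$, system \eqref{CE} has a solution $(\hat u(t,z)e_3,\hat p(t,z))$ in a layer $|z|<\hat f(t)$, with data $\hat u=\delta G$, $\hat p=0$, $\hat f=\frac12$. It satisfies $\hat f=\frac12+O(\e\delta)$ and
\[
(\e\p_t)^j\p_z^l(\hat u,\e\hat p)=O(\delta),\qquad j+l\le4 .
\]
The acceleration $a=\hat f''$ of its boundary satisfies
\begin{equation}\label{a}
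a=\frac\delta\e\big(\mathsf g(t/\e)+o(1)\big),\qquad |\dot a|\le\frac\delta{\e^2}(2+o(1)).
\end{equation}
\end{lem}
\begin{proof}
Use the Lagrangian variable $y\in(-\frac12,\frac12)$ and the time $\tau=t/\e$, and write $(\hat u,\e\hat p)=\delta(\mathsf v,\mathsf q)$. The equations become
\[
\mathsf v_\tau+\mathsf q_y=0,\qquad (1+\gamma\e\delta\mathsf q)^{-1-1/\gamma}\mathsf q_\tau+\mathsf v_y=0,\qquad \mathsf q(\tau,\pm\tfrac12)=0 .
\]
The data are constant near the endpoints, so the classical theory \cite{LY} gives a smooth local solution, which continues as long as it is bounded in $C^1$.

The derivatives $\p_\tau^j$, $j\le7$, satisfy the same boundary condition, and the equations express $y$-derivatives through them. As long as the sum $E$ of their energies is bounded, it satisfies $dE/d\tau\lesssim\e\delta E$. On our interval $\e\delta\tau\lesssim\e^{2/3}\log(1/\e)=o(1)$, so $E$ stays bounded.

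The same estimate shows that $(\mathsf v,\mathsf q)$ differs from the solution of the linear problem by $o(1)$, together with its derivatives up to order four. The linear solution has $\mathsf v=\frac12(G(y+\tau)+G(y-\tau))$, which equals $G(\frac12+\tau)$ at $y=\frac12$. This gives \eqref{a}. The bound for $\hat f$ follows from conservation of mass.
\end{proof}

Extend $\hat u$ and $\hat p$ to $z>\hat f$ by a fixed extension operator in the variable $z-\hat f$, preserving the bounds. Define $\hat\rho$ by the equation of state.

\subsection{The perturbation and its relative energy}
Fix $0\le\varsigma\in C_c^\infty(1,2)$, not identically zero. We take $\psi(0)=0$, $p(0)=0$ and
\begin{equation}\label{baddata}
u(0)=\Big(\delta G(z)+\e^{M+1}k^{1/2}\cos(kx_1)\,\varsigma\big(k(\tfrac12-|z|)\big)\operatorname{sgn}z\Big)e_3 .
\end{equation}
Then $\|u(0)\|_M\lesssim\delta$. Near each face these data coincide with those of a rigid translation, so they are compatible to all orders.

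Suppose that a smooth solution exists on $[0,T^\e]$. By uniqueness it is two-dimensional, $2\pi/k$-periodic in $x_1$, and invariant under the reflections in $x_1$ and in $z$. We work in the upper half
\[
\DD^+=\{0<z<\hat f(t)+\zeta(t,x_1)\},
\]
on whose lower side $u_3=0$. Integrals in $x_1$ are normalized to be averages, and $\zeta'=\p_1\zeta$.

Choose $P$ with $\rho P'(\rho)-P(\rho)=p(\rho)$. Put $w=u-\hat ue_3$ and $e=P(\rho)-P(\hat\rho)-P'(\hat\rho)(\rho-\hat\rho)$. Then
\begin{equation}\label{e}
p-\hat p-p'(\hat\rho)(\rho-\hat\rho)=(\gamma-1)e,\qquad |\rho-\hat\rho|\lesssim\e e^{1/2}+\e^2e .
\end{equation}
Define the relative energy and the amplitude of the resonant mode by
\begin{gather*}
\R=\sr^2=\int_{\DD^+}\Big(\frac12\rho|w|^2+e\Big)+\sigma\int\big(\sqrt{1+\zeta'^2}-1\big),\\
X=\int_{\DD^+}\rho\chi,\qquad \chi=\cos(kx_1)\big(e^{\ell(z-\hat f)}+e^{-\ell(z+\hat f)}\big).
\end{gather*}
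In the next three lemmas we assume that $\sr\le\e^{1/4}$.

\begin{lem}\label{L:geom}
We have $\int|\zeta'|+k\|\zeta\|_{L^\infty}\lesssim\sr$ and $\int_{\DD^+}|\rho-\hat\rho|\lesssim\e\sr$. Moreover,
\begin{equation}\label{modes}
\int\zeta\cos kx_1=X+o(\sr/k),\qquad \int\zeta^2\le2X^2+\frac{1+o(1)}{2\sigma k^2}\,\R .
\end{equation}
\end{lem}
\begin{proof}
Split $\zeta'=\alpha_1+\alpha_2$, where $\alpha_1$ is the part on which $|\zeta'|\le\sr^{1/2}$. Then
\[
\frac\sigma2\int\alpha_1^2\le(1+o(1))\R,\qquad \int|\alpha_2|\lesssim\sr^{3/2}.
\]
So $\int|\zeta'|\lesssim\sr$, and by periodicity the oscillation of $\zeta$ is $O(\sr/k)$.

The two solutions have the same mass, and $\hat\rho=1+O(\e\delta)$. With \eqref{e}, this bounds the volume of $\DD^+$ and gives $\int|\rho-\hat\rho|\lesssim\e\sr$. It also gives $|\int\zeta|\lesssim\e\sr+\e\|\zeta\|_{L^\infty}$. Hence $\|\zeta\|_{L^\infty}\lesssim\sr/k$ and $\int\zeta=o(\sr/k)$.

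For any bounded function $\mathsf h(z)$ we have
\begin{equation}\label{cos}
\Big|\int_{\DD^+}\mathsf h\cos kx_1\Big|+\Big|\int_{\DD^+}\rho\,\mathsf h\cos kx_1\Big|\lesssim\frac\sr k\,\sup|\mathsf h|,
\end{equation}
where the supremum is over $0\le z\le\hat f+1/k$. Indeed, $\rho$ may be replaced by $\hat\rho$, and then the region $0<z<\hat f$ contributes nothing. It follows that $\int_{\DD^+}(\rho-1)\chi=O(\e\sr)$. Integration in $z$ gives
\begin{equation}\label{intchi}
\int_{\DD^+}\chi=\int\zeta\cos kx_1+O(\R/k+e^{-k/2}\sr).
\end{equation}
This proves the first part of \eqref{modes}.

Finally, $\zeta$ is even. Apart from its mean and its $\cos kx_1$ component, it has only frequencies $jk$ with $|j|\ge2$. The $L^2$ norm of that part is at most $\frac1{2k}\|\alpha_1\|_{L^2}+\frac Ck\|\alpha_2\|_{L^1}$. This proves the second part.
\end{proof}

Put $\Lambda_0=\ell\delta/\pi^2$, which is comparable to $\lambda$.

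\begin{lem}\label{L:rel}
There is a function $\tilde\R=(1+o(1))\R$ such that
\[
\frac{d\tilde\R}{dt}\le(2+o(1))\Lambda_0\tilde\R+C\lambda(kX)^2 .
\]
\end{lem}
\begin{proof}
Let $F_1=\hat u_t+\hat u\hat u_z+\hat p_z/\hat\rho$ and $F_2=\hat\rho_t+(\hat\rho\hat u)_z$. They vanish for $z\le\hat f$, so on $\DD^+$
\[
\e|F_1|+|F_2|\lesssim\delta(z-\hat f)_+^2\lesssim\delta\R/k^2 .
\]
For $\mathsf E=\frac12\rho|w|^2+e$, the equations give the identity
\[
\p_t\mathsf E+\di\big(\mathsf Eu+(p-\hat p)w\big)=-\big(\rho w_3^2+(\gamma-1)e\big)\hat u_z-\rho w_3F_1-P''(\hat\rho)(\rho-\hat\rho)F_2 .
\]
The integral of the right side is $O(\delta\R+\delta\e^{-1}k^{-2}\sr\R)=o(\lambda)\R$.

The boundary term is $-\int(\sigma\HH-\hat p)\,w\cdot N$, where $w\cdot N=\zeta_t-\hat u(\hat f+\zeta)+\hat u(\hat f)$. Integration by parts gives
\[
-\sigma\int\HH\,w\cdot N=-\sigma\frac d{dt}\int\sqrt{1+\zeta'^2}+O(\delta\R).
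\]
Let $\Pi(t,\zeta)=-\int_0^\zeta\hat p(t,\hat f+y)\,dy$. At $z=\hat f$ we have $\hat p=0$ and $\hat p_z=-a$. Hence $\Pi=O(\delta\e^{-1}\zeta^2)$ and $\p_t\Pi=\frac12\dot a\zeta^2+O(\delta\e^{-2}|\zeta|^3)$, where $\p_t$ is taken at fixed $\zeta$. Since $\delta\e^{-2}k^{-2}\sim\lambda$,
\[
\int\hat p\,w\cdot N=-\frac d{dt}\int\Pi+\frac{\dot a}2\int\zeta^2+o(\lambda)\R .
\]
Set $\tilde\R=\R+\int\Pi$. The added term is $O(\e\lambda\R)=o(\R)$. The lemma now follows from \eqref{a} and \eqref{modes}, because $\delta/(2\sigma\e^2k^2)=2\Lambda_0$ by \eqref{reson}.
\end{proof}

\subsection{Mathieu's equation}
\begin{lem}\label{L:mat}
We have $\ddot X+(\varpi^2+\ell a)X=O(k^2\R+\delta k\sr)$.
\end{lem}
\begin{proof}
Since $\p_t\chi=-\ell\hat f'\chi$,
\[
\ddot X=\int_{\DD^+}\rho D_t^2\chi=-\int_{\DD^+}\nabla p\cdot\nabla\chi-\ell aX+\int_{\DD^+}\rho\,(w\cdot\nabla+\hat u\p_z-\ell\hat f')^2\chi,
\]
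where the coefficients in the last operator are not differentiated. On the main part of $\chi$, the operator $\hat u\p_z-\ell\hat f'$ acts as multiplication by $\ell(\hat u-\hat f')=O(\delta k|z-\hat f|)$. The other part of $\chi$ is exponentially small. So the term quadratic in $w$ is $O(k^2\R)$, and the term linear in $w$ is $O(\delta k\sr)$. The term without $w$ is $O(\delta^2\sr/k)$ by \eqref{cos}.

By \eqref{reson}, $\Delta\chi=-\e^2\varpi^2\chi$. Also $\p_z\chi=0$ at $z=0$. Hence
\[
-\int_{\DD^+}\nabla p\cdot\nabla\chi=-\varpi^2\int_{\DD^+}\e^2p\,\chi-\sigma\int\HH\,N\cdot\nabla\chi .
\]
By \eqref{e},
\[
\e^2p=\rho-1+\mathsf h_0(z)+\mathsf h_1(z)(\rho-\hat\rho)+(\gamma-1)\e^2e,\qquad \mathsf h_0=O(\e^2\delta^2),\quad \mathsf h_1=O(\e\delta).
\]
With \eqref{cos} and \eqref{intchi}, we get
\[
-\varpi^2\int_{\DD^+}\e^2p\,\chi=-\varpi^2X+\varpi^2\int\zeta\cos kx_1+O(k^2\R+\delta\sr).
\]
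The unit tangent $(1,\zeta')/\sqrt{1+\zeta'^2}$ has derivative $-\HH N$. Integrating by parts and expanding $e^{\ell\zeta}$, we find
\begin{align*}
-\sigma\int\HH\,N\cdot\nabla\chi&=-\sigma\int\frac{\chi_{11}+2\zeta'\chi_{1z}+\zeta'^2\chi_{zz}}{\sqrt{1+\zeta'^2}}\\
&=\sigma\int\big(k^2\ell\,\zeta\cos kx_1+2k\ell\,\zeta'\sin kx_1\big)+O(k^2\R+e^{-k/2}\sr)\\
&=-\sigma k^2\ell\int\zeta\cos kx_1+O(k^2\R+e^{-k/2}\sr).
\end{align*}
The errors here involve only $\sqrt{1+\zeta'^2}-1$, $k^2\zeta^2$ and $k|\zeta\zeta'|$, whose integrals are $O(\R)$. Since $\varpi^2=\sigma k^2\ell$, the two terms containing $\int\zeta\cos kx_1$ cancel.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Define $\xi=(\xi_1,\xi_2)$ by
\[
kX=\xi_1\cos\varpi t+\xi_2\sin\varpi t,\qquad k\dot X=\varpi(-\xi_1\sin\varpi t+\xi_2\cos\varpi t).
\]
For the data \eqref{baddata} we have $X(0)=0$ and $\dot X(0)\sim\e^{M+1}k^{1/2}$, with $\dot X(0)>0$. Thus $\xi_1(0)=0$ and $\xi_2(0)\sim\sr(0)\sim\e^{M+1}$.

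Write $\mathsf S=\sin\frac{\pi\tau}2$ and $\mathsf C=\cos\frac{\pi\tau}2$. By Lemma \ref{L:mat} and \eqref{a},
\[
\dot\xi=\frac{2\ell\delta}\pi\mathsf K(t/\e)\xi+o(\lambda)(|\xi|+\sr)+O(\R/\e),\qquad
\mathsf K(\tau)=\mathsf g(\tau)\begin{pmatrix}\mathsf{SC}&\mathsf S^2\\-\mathsf C^2&-\mathsf{SC}\end{pmatrix}.
\]
The matrix $\mathsf K$ is $2$-periodic, with mean $\frac{g_1}4\operatorname{diag}(-1,1)$. Let $\mathsf P$ be the periodic primitive of $\mathsf K$ minus its mean, with $\mathsf P(0)=0$. Put
\[
\tilde\xi=\Big(I-\frac{2\ell\delta\e}\pi\mathsf P(t/\e)\Big)\xi .
\]
Since $\e\lambda\le\e^{1/3}$, we have $\tilde\xi=\xi+o(|\xi|)$, and
\begin{equation}\label{avg}
\frac{d\tilde\xi}{dt}=\Lambda\operatorname{diag}(-1,1)\,\tilde\xi+o(\lambda)(|\tilde\xi|+\sr)+O(\R/\e),\qquad \Lambda=\frac{\pi g_1}2\Lambda_0\ge\frac54\Lambda_0 .
\end{equation}

Choose $K$ large, then $c_1$ small, then $k$ large. We claim that the inequalities
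\begin{equation}\label{cone}
|\tilde\xi_1|<\tilde\xi_2,\qquad \tilde\R<K\tilde\xi_2^{\,2}
\end{equation}
persist as long as $\tilde\xi_2\le c_1\e\lambda$. They hold at $t=0$. While they hold, $\sr\le\e^{1/4}$, and the errors in \eqref{avg} are at most $(o(1)+CKc_1)\lambda\tilde\xi_2\le\Lambda\tilde\xi_2/10$. Hence
\begin{equation}\label{grow}
\frac98\Lambda_0\tilde\xi_2\le\frac{d\tilde\xi_2}{dt}\le2\Lambda\tilde\xi_2 .
\end{equation}
At a first time with $|\tilde\xi_1|=\tilde\xi_2$, the left side would be decreasing and the right side increasing, which is impossible. At a first time with $\tilde\R=K\tilde\xi_2^{\,2}$, Lemma \ref{L:rel} and \eqref{grow} would give
\[
\frac d{dt}\big(\tilde\R-K\tilde\xi_2^{\,2}\big)\le\Big(\big(-\tfrac14+o(1)\big)K\Lambda_0+C\lambda\Big)\tilde\xi_2^{\,2}<0,
\]
which is also impossible. This proves the claim.

By \eqref{grow}, $\tilde\xi_2$ reaches $c_1\e\lambda$ at a time $t_1\lesssim\lambda^{-1}\log(1/\e)$. So $t_1\le T^\e$ if the constant in $T^\e$ is large. Also by \eqref{grow}, $t_1>4\e$ and $\tilde\xi_2=(1+o(1))c_1\e\lambda$ on $[t_1-4\e,t_1]$. This interval contains times $t_\pm$ with $\sin\varpi t_\pm=\pm1$. At these times \eqref{modes} gives
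\begin{equation}\label{final}
\int\zeta\cos kx_1=\pm(1+o(1))\frac{c_1\e\lambda}k .
\end{equation}
Therefore $|\psi(t_\pm)|_{5/2}\gtrsim k^{3/2}\e\lambda\sim\lambda$.

It remains to bound $\nabla u$ from below. One period of the surface has length $O(1/k)$, so the oscillation of $u$ along the surface is $O(\|\nabla u\|_{L^\infty}/k)$. By symmetry, $u_1=0$ at $x_1=0$. Hence
\[
\Big|\frac d{dt}\int\zeta\cos kx_1\Big|=\Big|\int(u_3-u_1\zeta')\cos kx_1\Big|\lesssim\frac1k\|\nabla u\|_{L^\infty}.
\]
Since $|t_+-t_-|\le4\e$, \eqref{final} forces $\|\nabla u\|_{L^\infty}\gtrsim\lambda$ at some time between $t_-$ and $t_+$. This proves \eqref{infl}. \qed

\medskip
Corollary \ref{C1} follows at once. Indeed $T_\e=\min(T,c/L)$, while $T^\e=C/L$ and $\lambda=L\log(1/\e)$.

\section{The initial data}\label{s:data}
\subsection{The compatibility conditions}
The compatibility condition of order $j\ge0$ is
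\[
\mathcal K_j:=(\e D_t)^j(q-\e\sigma\HH)\big|_{t=0}=0\quad\text{on }\p\DD_0,
\]
where the material derivatives are computed from the equations. It depends only on the derivatives of the data at $\p\DD_0$. This proves the last statement of Theorem \ref{T3}.

\subsection{Proof of Theorem \ref{T3}}
Near each face use coordinates $(x',y)$, where $y$ is $x_3$ minus the height of the face. We have
\[
\e D_tu=-\rho^{-1}\nabla q,\qquad \e D_tq=-b^{-1}\di u,\qquad [\e D_t,\nabla]=-\e\nabla u_i\nabla_i .
\]
Moreover, $(\e D_t)^j\HH$ involves only tangential derivatives of $(\e D_t)^iu$ with $i<j$. By induction,
\[
\mathcal K_j=c_j\,\p_y^jf_j+\mathcal K_j',\qquad f_j=q\ \text{ for even }j,\qquad f_j=u\cdot N\ \text{ for odd }j .
\]
Here $c_j$ is a nonvanishing smooth function of $\e q$ and $\cp\psi$, with $c_0=1$. The term $\mathcal K_j'$ depends smoothly on $\e$ and on finitely many tangential derivatives of $\p_y^i(u,q)$ with $i<j$.

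For $(u,q)=(u^\circ(0),0)$ and $\e=0$, every $\mathcal K_j$ vanishes, because $\di u^\circ=0$. We can therefore solve $\mathcal K_0=\mathcal K_1=\dots=0$ successively, adding a correction $\mathsf g_j(x')$ to the boundary value of $\p_y^jq$ for even $j$, and of $\p_y^ju_3$ for odd $j$. Each $\mathsf g_j$ is smooth and is $O(\e)$ in every Sobolev norm.

To realize these corrections, add $\mathsf g_j(x')\,y^j\chi_0(y/\iota_j)/j!$ to $q$ or $u_3$, where the cutoff $\chi_0$ equals $1$ near $0$. Take $\iota_j$ small and fixed for $j\le M$. For $j>M$, take $\iota_j$ so small that the $j$th term has $C^{j-1}$ norm at most $2^{-j}\e$. The sum is smooth, has the required derivatives at the boundary, and is $O(\e)$ in $H^M$. \qed

\appendix
\section{Basic estimates}
We list the standard estimates used above. For elliptic and div-curl estimates with Sobolev coefficients, see \cite{CS,Lannes,SZ}.

For $\ell\ge0$ and smooth $F$,
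\begin{equation}\label{A:prod}
\begin{gathered}
\|fg\|_\ell\lesssim\|f\|_{L^\infty}\|g\|_\ell+\|f\|_\ell\|g\|_{L^\infty},\qquad \|fg\|_\ell\lesssim\|f\|_{\max(\ell,2)}\|g\|_\ell,\\
\|F(f)\|_\ell\le C(\|f\|_{L^\infty})(1+\|f\|_\ell),
\end{gathered}
\end{equation}
and the same bounds hold on $\Gamma$.

Suppose now that $|\psi|_{s+3/4}$ and $\|\rho\|_{s-1/4}$ are bounded, and that $J$ and $\rho$ are bounded below. The Dirichlet problem satisfies
\begin{equation}\label{A:dir}
\begin{aligned}
\|f\|_\ell&\lesssim\|\di(\rho^{-1}\nabla f)\|_{\ell-2}+|f|_{\ell-1/2},&&2\le\ell\le s,\\
\|f\|_\ell&\lesssim\|\Delta f\|_{\ell-2}+|f|_{\ell-1/2},&&2\le\ell\le s+1 .
\end{aligned}
\end{equation}
At the top order the dependence on the boundary is linear:
\begin{equation}\label{A:tame}
\|\Delta_D^{-1}f\|_{s+3/2}+|\p_n\Delta_D^{-1}f|_s\lesssim(1+|\psi|_{s+1})\|f\|_{s-1/2}.
\end{equation}
For vector fields and $\ell\in\{1,s\}$,
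\begin{equation}\label{A:dc}
\|X\|_\ell\lesssim\|\di X\|_{\ell-1}+\|\curl X\|_{\ell-1}+|X\cdot N|_{\ell-1/2}+\|X\|_0 .
\end{equation}
On the boundary,
\begin{equation}\label{A:surf}
\begin{aligned}
|f|_\ell&\lesssim|\mathsf M:\cp^2f|_{\ell-2}+|f|_0,&&2\le\ell\le s+1,\\
|f|_\ell&\lesssim|\mathcal Lf|_{\ell-2}+|f|_0,\qquad |f|_\ell\lesssim|\G f|_{\ell-1}+|f|_0,&&2\le\ell\le s,\\
|f|_{1/2}^2&\lesssim\int_{\p\DD_t}f\,\G f\,dS+|f|_0^2 .
\end{aligned}
\end{equation}

\end{document}
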